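# Stable spinning vortex rings in an Abelian gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Witten's $U(1)\times U(1)$ gauge theory on Minkowski space has smooth, finite-energy, stationary vortex rings with nonzero angular momentum (vortons). We prove that they are orbitally stable, with no symmetry assumption on the perturbation. The result holds for almost all couplings in the superconducting range, every value of the electromagnetic coupling, every frequency below the mass, and every large winding number. At frequency zero it gives stable static rings (cosmic springs).

## 1. Introduction

### 1.1 Known results

Benci and Fortunato [1] constructed three-dimensional vortices for the Klein–Gordon–Maxwell equations with a positive potential and small electromagnetic coupling; see also [2]. These are finite-energy stationary solutions with angular momentum and a solenoid-like magnetic field. They also showed that their equations have no such solution when the potential is of Higgs type. Their construction does not give stability, and simulations of the ungauged equation suggest instability [3].

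The main candidate for a stable three-dimensional vortex is a closed loop of Witten's superconducting string [4]. Static loops held open by their magnetic field, called springs, were studied in [5,6]. Spinning loops, called vortons, were proposed by Davis and Shellard [7]. The review [8] discusses the existence problem for these objects. The evidence so far has been of three kinds.

- Stability has been analysed in effective elastic string models [9].
- A numerical search for springs found none, because the current is quenched before it can support the loop [10].
- Garaud, Radu and Volkov [11] computed thick gauged vortons and tested their stability in the ungauged limit. Battye and Cotterill [12] computed thin vortons with an ungauged condensate and observed them to persist in simulations.

To our knowledge, there is no previous proof that vortons or springs exist. Nor do we know a proof of orbital stability for a spinning vortex of any Abelian gauge theory in three space dimensions. We prove both existence and stability in Witten's model.

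### 1.2 The model and the theorem

There are two complex fields $\phi,\sigma$, with gauge potentials $(B_0,B)$ and $(A_0,A)$. Put $D\sigma=(\nabla-iA)\sigma$, $D_t\sigma=(\partial_t+iA_0)\sigma$ and $E_A=-\partial_tA-\nabla A_0$, and likewise for $\phi,B$. With $\Psi=(\phi,B,\sigma,A)$, the Lagrangian is $E_{\rm kin}-E$, where
$$E_{\rm kin}=\tfrac12\int |D_t\phi|^2+|E_B|^2+|D_t\sigma|^2+q^{-2}|E_A|^2,$$
$$E(\Psi)=\int \tfrac12\big(|D\phi|^2+|\operatorname{curl}B|^2+|D\sigma|^2+q^{-2}|\operatorname{curl}A|^2\big)+U(|\phi|,|\sigma|),$$
$$U(f,s)=\tfrac\lambda4(1-f^2)^2+\tfrac12(\beta f^2-\gamma)s^2+\tfrac\kappa4s^4 .$$
All five couplings are positive. The equations for $(\sigma,A)$ are those of [1], with a mass that depends on the Higgs field $\phi$.

Let $f_*$ be the modulus of a minimizing radial vortex of degree one for the planar problem with $\sigma=0$. Let $\gamma_0=\inf\operatorname{spec}(-\Delta+\beta f_*^2)$ on $L^2(\mathbb R^2)$. Every potential well binds in two dimensions, so $\gamma_0<\beta$. The superconducting range is
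$$\gamma_0<\gamma<\min\{\beta,\sqrt{\lambda\kappa}\}. \tag{1.1}$$
The lower bound says that $\sigma$ condenses in the vortex core. The upper bound says that $|\phi|=1$, $\sigma=0$ is the true vacuum, in which $\sigma$ has mass $m=\sqrt{\beta-\gamma}$.

Write $\langle z,z'\rangle=\operatorname{Re}\bar zz'$. A *state* $S$ consists of
$$\Psi\in(1+H^1)\times H^1\times H^1\times\dot H^1,\qquad (D_t\phi,E_B,D_t\sigma,E_A)\in L^2,$$
subject to the Gauss laws. In particular $\operatorname{div}E_A=q^2J_0$, where $J_0=-\langle i\sigma,D_t\sigma\rangle$. Its energy is $\mathcal E=E_{\rm kin}+E$ and its charge is $Q=\int J_0$.

Let $\mathcal G$ be the group generated by rigid motions and by gauge transformations $(\chi_1,\chi_2)$ with $\chi_1\in H^2$ and $\nabla\chi_2\in\dot H^1$. We use cylindrical coordinates $(r,\theta,z)$. The constant $\mu>0$ is the energy per unit length of the straight string, defined in §2.

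**Theorem 1.** *Fix $\lambda,\kappa,\beta>0$. For almost every $\gamma$ in (1.1), every $q>0$ and every $\omega\in(-m,m)$, the following holds for all sufficiently large integers $N$.*

**(Existence.)** *The field equations have a smooth finite-energy solution with $B_0=0$, with $\phi,B,A_0,A$ static and axisymmetric, and with*
$$\sigma=s(r,z)e^{i(N\theta-\omega t)},\qquad s>0\ \text{ for } r>0 .$$
*The field $\phi$ vanishes exactly on a circle and has degree one around it. As $N\to\infty$, the radius, energy and charge satisfy*
$$R_N\sim\frac Nq\sqrt{\frac{\pi}{\mu\log N}},\qquad \mathcal E\sim4\pi\mu R_N,\qquad Q=\frac{(4\pi^2\omega+o(1))R_N}{q^2\log R_N}.$$
*The angular momentum about the axis is $NQ$, which is nonzero if $\omega\ne0$.*

**(Stability.)** *Let $S_N$ be this solution at $t=0$, and let $d(S)=\inf_{g\in\mathcal G}\|gS-S_N\|$. There are $\delta_N,C_N>0$ such that every state with $d(S)<\delta_N$ satisfies*
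$$C_N^{-1}d(S)^2\le(\mathcal E-\omega Q)(S)-(\mathcal E-\omega Q)(S_N)\le C_Nd(S)^2. \tag{1.2}$$
*Let $S(t)$ be any solution that is continuous in the state space and conserves $\mathcal E$ and $Q$. If $d(S(0))<\delta_N/C_N$, then $d(S(t))\le C_Nd(S(0))$ throughout its interval of existence.*

The proof uses nothing else about the Cauchy problem. For global existence in gauge theories with positive quartic potentials, see [13].

Our rings are supported mainly by magnetic pressure, and the threshold for $N$ is not effective. We make no claim about $q=0$, or about stability in the one-field model of [1].

### 1.3 Method and conventions

A ring of radius $R$ has inductance of order $R\log R$. A current $I$ of order $(\log R)^{-1/2}$ therefore balances the tension, and so small a current is not quenched. This is the spring mechanism of [5,6].

The difficulty is stability. In the bending modes, tension and magnetic pressure cancel to leading order. We eliminate the magnetic field by a duality inequality and compute the next term. For the vertical and radial modes of wave number $k\ge2$, our lower bound is asymptotically a positive multiple of
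$$\big(2k^2-\tfrac32\big)S_k-\tfrac{k^2}2\quad\text{and}\quad\big(2k^2-\tfrac12\big)S_k-\tfrac{k^2}2-1,\qquad S_k=\sum_{l=1}^k\frac1{2l-1}. \tag{1.3}$$
Both expressions vanish at $k=1$, as Euclidean invariance requires, and both are positive for $k\ge2$.

We eliminate $A_0$ as in [1]. Section 2 adapts the Perron–Frobenius method of Gustafson and Sigal [14]. Section 6 is the energy–charge method of [15].

By time reversal we assume $\omega\ge0$. Constants $c,C$ do not depend on $N$, and $o(1)$ refers to $N\to\infty$. We put $L=(\log N)^2$. A quantity is *negligible*, written $\epsilon_N$, if it is $O(N^{-n})$ for every $n$. For example, $N^Ce^{-cL}$ is negligible.

## 2. The straight string

For $u=(\phi,B,s)$ with $s$ real, on $\mathbb R^2$ or $\mathbb R^3$, let
$$e(u)=\tfrac12\big(|D\phi|^2+|\operatorname{curl}B|^2+|\nabla s|^2\big)+U(|\phi|,s).$$
For a perturbation $X=(\xi,b,\eta)$ put $DX=(D\xi,\nabla b,\nabla\eta)$. Then
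$$e(u+X)=e(u)+e_u'(X)+\tfrac12e_u''(X)+O(|X|^2|DX|+|X|^3+|X|^4), \tag{2.1}$$
where
$$e''_u(X)=|D\xi-ib\phi|^2+2b\cdot\langle iD\phi,\xi\rangle+|\operatorname{curl}b|^2+|\nabla\eta|^2+U'',$$
$$U''=\big(\lambda(|\phi|^2-1)+\beta s^2\big)|\xi|^2+2\lambda\langle\phi,\xi\rangle^2+4\beta s\eta\langle\phi,\xi\rangle+(\beta|\phi|^2-\gamma+3\kappa s^2)\eta^2 .$$
The gauge directions are $G\chi=(i\chi\phi,\nabla\chi,0)$, and $G^*X=\langle i\phi,\xi\rangle-\operatorname{div}b$. Integration by parts gives
$$\mathcal Q_u(X):=\int e_u''(X)+(G^*X)^2=\int|DX|^2+\mathcal V_u(X), \tag{2.2}$$
$$\mathcal V_u(X)=|\phi|^2|b|^2+\langle i\phi,\xi\rangle^2+4b\cdot\langle iD\phi,\xi\rangle+U''.$$
In the vacuum, $\mathcal V_u(X)\ge c(|\xi|^2+|b|^2)+m^2\eta^2$.

If $\phi,B$ satisfy their Euler–Lagrange equations for the given $s$, gauge invariance implies that $\int e''_u(X)$ is unchanged by $X\mapsto X+G\chi$. The covariant translation modes are
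$$Z_j=\partial_ju-GB_j=(D_j\phi,\ \iota_{\partial_j}dB,\ \partial_js).$$

In polar coordinates $(\rho,\vartheta)$ on $\mathbb R^2$, consider
$$u=\big(f(\rho)e^{i\vartheta},\ (1-g(\rho))\nabla\vartheta,\ s(\rho)\big),\qquad g(0)=1,\quad 1-f,\ s\in H^1(\mathbb R^2).$$
Let $\mu=\mu(\gamma)$ be the infimum of $\int_{\mathbb R^2}e(u)$ over this class.

**Proposition 2.** *For almost every $\gamma$ in (1.1) there is a minimizer $u_0$ with $s>0$ such that $\mathcal Q_{u_0}\ge0$ on $H^1(\mathbb R^2)$, with kernel $\operatorname{span}(Z_1,Z_2)$.*

*Proof.* **Existence.** By truncation we may assume $0\le f,g\le1$ and $s\ge0$. Then (1.1) gives
$$U=\tfrac\lambda4(1-f^2)^2-\tfrac\gamma2(1-f^2)s^2+\tfrac\kappa4s^4+\tfrac{m^2}2f^2s^2\ge c\big((1-f)^2+s^2\big),$$
and the direct method gives a minimizer. As for the ordinary vortex [16], elliptic regularity and the radial equations show that it is a smooth solution on $\mathbb R^2$. They also show that $f,g>0$, that $f'(0)>0$, and that $1-f,g,s$ decay exponentially with their derivatives.

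Since $\gamma>\gamma_0$, adding a small condensate to the bare vortex lowers the energy. Hence $s\not\equiv0$, and so $s>0$. The equation $(g'/\rho)'=gf^2/\rho$ gives $F:=-g'/\rho>0$.

**Monotonicity.** Differentiating the equations for $f$ and $s$ gives
$$\Big(-\Delta+\frac{1+g^2}{\rho^2}+U_{ff}\Big)f'+U_{fs}s'=\frac{2g^2f}{\rho^3}-\frac{2gg'f}{\rho^2}>0,$$
$$\Big(-\Delta+\frac1{\rho^2}+U_{ss}\Big)s'+U_{fs}f'=0 .$$
Test with $x_1=\min(f',0)$ and $x_2=\max(s',0)$, and add. Since $U_{fs}=2\beta fs>0$,
$$\mathcal Q_{u_0}(x_1e^{i\vartheta},0,x_2)+\int\rho^{-2}(x_1^2+x_2^2)\le0 .$$
The first term is nonnegative by minimality, so $x_1=x_2=0$. The strong maximum principle gives $f'>0>s'$ for $\rho>0$.

**Angular modes $k\ge1$.** Each such Fourier sector consists of two orthogonal rotated copies of the space of perturbations
$$\xi=e^{i\vartheta}(x_1\cos k\vartheta-ix_2\sin k\vartheta),\quad b=x_3\sin k\vartheta\,e_\rho+x_4\cos k\vartheta\,e_\vartheta,\quad\eta=-x_5\cos k\vartheta,$$
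with $x_i=x_i(\rho)$. After averaging in $\vartheta$, and up to a common factor, the mixed terms in (2.2) are
$$-\frac{4k}{\rho^2}(gx_1x_2+x_3x_4)-4f'x_2x_3-\frac{4gf}\rho x_1x_4-4\beta fs\,x_1x_5=:-2\sum_{i<j}a_{ij}x_ix_j. \tag{2.3}$$
The only other term depending on $k$ is $k^2|x|^2/\rho^2$.

For $k=1$, the zero mode $Z_1$ has components $z=(f',gf/\rho,F,F,-s')$, all positive. Substitute $x_i=z_it_i$. For $x$ compactly supported in $(0,\infty)$, the form becomes
$$\int\Big(\sum_i z_i^2t_i'^2+\sum_{i<j}a_{ij}z_iz_j(t_i-t_j)^2\Big)\rho\,d\rho .$$
By density and Fatou's lemma, this is a lower bound for general $x$. The nonzero $a_{ij}$ connect all five indices. So the form is nonnegative, with kernel $\mathbb Rz$.

For $k\ge2$ the integrand exceeds that for $k=1$ by at least $(k-1)^2|x|^2/\rho^2$, because $g\le1$. These sectors have no kernel.

**The mode $k=0$.** It splits into two blocks. The first is $X=(ix_2e^{i\vartheta},x_3e_\rho,0)$. By gauge invariance and density, $\int e''(X)\ge\int f^2((x_2/f)'-x_3)^2$. A null vector of $\mathcal Q_{u_0}$ in this block therefore satisfies $X=G(x_2/f)$ and $G^*X=0$, so it vanishes.

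The second block, $(x_1,x_4,x_5)$, is tangent to the class over which we minimized. The form is therefore nonnegative there. Suppose it has a null vector $X\ne0$. By (2.3), we may replace $x_1,x_4,x_5$ by their absolute values. If $x_5\equiv0$, the linearized equations force $x_1\equiv0$ and then $x_4\equiv0$. Hence $\int s\eta\ne0$.

For any $K\in\mathbb R$, the competitor $u_0+K\varepsilon X$ now gives
$$\mu(\gamma+\varepsilon)\le\mu(\gamma)-\frac\varepsilon2\int s^2-K\varepsilon^2\int s\eta+O(|\varepsilon|^3).$$
Since $K$ is arbitrary, $\mu$ has no second-order Taylor expansion at $\gamma$. But $\mu$ is an infimum of affine functions of $\gamma$. It is therefore concave and has such an expansion almost everywhere. ∎

Fix such $\gamma$ and $u_0$ from now on.

## 3. Construction of the ring

### 3.1 Preliminaries

Write $y=(r,z)$, $y_R=(R,0)$, $\rho=|y-y_R|$ and $d\nu=(r/R)\,dy$ on the half-plane $r>0$. A field is *meridional* if it is axisymmetric and its vector part has no $e_\theta$ component. For meridional $X$ put
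$$\|X\|^2=\int(|DX|^2+|X|^2)\,d\nu,$$
where $D$ is the three-dimensional derivative. The index $j$ runs over $\{r,z\}$.

**Lemma 3.** *Let $R\to\infty$, and let $u$ be meridional fields such that*
$$u(y_R+\cdot)\to u_0\ \text{in }C^1_{\rm loc},\qquad\big|1-|\phi|\big|+|s|+|Z_r|+|Z_z|\le Ce^{-c\rho}. \tag{3.1}$$
*Let $0\le V\le m^2-c$, with $V(y_R+\cdot)\to0$ locally uniformly. Then, for large $R$ and all meridional $X\in H^1$,*
$$\int\big(e_u''(X)+(G^*X)^2-V\eta^2\big)d\nu+\sum_j\Big(\int\langle X,Z_j\rangle d\nu\Big)^2\ge c'\|X\|^2 .$$

*Proof.* Otherwise there is a sequence with $\|X\|=1$ and left side at most $o(1)$. Use (2.2). Outside a fixed disc about $y_R$, the integrand is at least $c(|DX|^2+|X|^2)$. Hence a local weak limit $X_\infty\in H^1(\mathbb R^2)$ satisfies
$$\mathcal Q_{u_0}(X_\infty)+\sum_j\Big(\int\langle X_\infty,Z_j\rangle\Big)^2\le0 .$$
By Proposition 2, $X_\infty=0$. So $X\to0$ in $L^2$ on that disc, and the left side is at least $c-o(1)$. This is a contradiction. ∎

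Consider points $x,x'\in\mathbb R^3$ with meridian coordinates $y,y'$ and $t=\theta-\theta'$. Then $|x-x'|=\sqrt{rr'}\,P$, where
$$P=\sqrt{\delta^2+p^2},\qquad p=2\sin\frac t2,\qquad\delta=\frac{|y-y'|}{\sqrt{rr'}} .$$
Put $\ell=\log(8/\delta)$. As $\delta\to0$,
$$\int_0^\pi\frac{dt}P=\ell+o(1),\qquad\int_0^\pi\frac{\cos t}P\,dt=\ell-2+o(1),\qquad\int_0^\pi\frac{\delta^2}{P^3}\,dt=1+o(1). \tag{3.2}$$
The solution of $-\Delta A=q^2J(y)e_\theta$ is $A=\alpha\nabla\theta$, with
$$\alpha(y)=q^2\int\Gamma(y,y')J(y')\,dy',\qquad\Gamma=\frac{\sqrt{rr'}}{2\pi}\int_0^\pi\frac{\cos t}{P}\,dt. \tag{3.3}$$

We seek a solution with $A=\alpha\nabla\theta$, $A_0=\omega-\Omega$ and $u=(\phi,B,s)$ meridional. Put
$$v=\frac{N-\alpha}r,\qquad J=s^2v,\qquad J_0=s^2\Omega,\qquad W=\beta|\phi|^2-\gamma+\kappa s^2-\Omega^2 .$$
The field equations are the Euler–Lagrange equations of $\int e(u)$ in $(\phi,B)$, together with
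$$-\Delta s+(v^2+W)s=0,\qquad-\Delta A=q^2Je_\theta,\qquad\Delta\Omega=q^2J_0. \tag{3.4}$$
The solution will have the reflection symmetry
$$(\phi,B_r,B_z,s)(r,-z)=(\bar\phi,-B_r,B_z,s)(r,z). \tag{3.5}$$
Define $R_0$ by $q^2\mu R_0^2\log R_0=\pi N^2$.

**Proposition 4.** *For large $N$ there are $R\sim R_0$ and a solution satisfying (3.1) and (3.5), with $s>0$ for $r>0$. The fields $\phi,B,A,\Omega$ and $\sigma=se^{iN\theta}$ are smooth on $\mathbb R^3$. The total current $I=\int J\,dy$ satisfies*
$$NI/R\to2\mu,\qquad q^2I^2\log R\to4\pi\mu. \tag{3.6}$$
*Moreover $v\ge0$, $0\le\Omega\le\omega$, and*
$$sv\le CIe^{-c\rho},\quad s\Omega\le CI^2e^{-c\rho},\quad|\nabla\Omega|\le\frac{CI^2}{1+\rho},\quad\sup_{\rho\le2L}(v+\Omega)\to0. \tag{3.7}$$
*Finally, $|Z_r|\le N^Cre^{-c\rho}$. Any fixed product of $s$, or a derivative of $s$, with $v$, $\Omega$, their derivatives and powers of $1/r$ is $O(N^Ce^{-c\rho})$.*

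The last statement makes such products negligible on $\rho\ge L/2$. It also justifies the integrations by parts at the axis in §§4–5.

### 3.2 Proof of Proposition 4

**Step 1: the variational problem.** Define
$$\mathcal M(s)=\inf_{A=\alpha\nabla\theta\in\dot H^1}\frac12\int\big(s^2v^2+q^{-2}|\nabla A|^2\big)r\,dy,$$
$$\mathcal K(s)=\min_{\Omega\in\omega+\dot H^1}\frac12\int\big(s^2\Omega^2+q^{-2}|\nabla\Omega|^2\big)r\,dy .$$
Here $\int|\nabla A|^2r\,dy=\int|\nabla\alpha|^2r^{-1}dy$. When $\mathcal M$ is finite, both minimizers are unique, and truncation gives $0\le\alpha\le N$ and $0\le\Omega\le\omega$. Their equations give
$$2\mathcal M=NI,\qquad2\mathcal K=\omega\int J_0\,r\,dy. \tag{3.8}$$
If $|\tilde s|\le|s|$, then
$$\mathcal M(\tilde s)\le\mathcal M(s),\qquad\mathcal K(s)-\mathcal K(\tilde s)\le\frac{\omega^2}2\int(s^2-\tilde s^2)\,r\,dy. \tag{3.9}$$

Cut off the profiles $1-f,g,s$ of $u_0$ between radii $L-1$ and $L$. Outside radius $L$ the result is the vacuum $(e^{i\vartheta},\nabla\vartheta,0)$. There, replace $\vartheta$ by a smooth circle-valued extension with three properties:

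- it is odd in the planar coordinate $y_2$;
- it vanishes for $y_1\ge2L$ and for $|y_2|\ge2L$;
- it is independent of $y_1$ for $y_1\le-2L$.

Translating to $y_R$ gives a smooth meridional field $u^R$ on $\mathbb R^3$, equal to $(1,0,0)$ outside a compact set. Until Step 5, $D,G,Z_j$ refer to $u^R$.

Let $\|X\|_{\rm ul}$ be the supremum of the covariant $H^1$ norms of $X$ over unit cubes in $\mathbb R^3$. Fix a small $\varepsilon_0>0$. With $u=u^R+X$, minimize
$$\Phi(R,X)=\int e(u)\,r\,dy+\mathcal M(s)-\mathcal K(s)+\tfrac12|\mathcal T|^2,$$
$$\mathcal T=\Big(G^*X,\ R^{1/2}\!\int\langle X,Z_r\rangle d\nu\Big)\in L^2(r\,dy)\times\mathbb R .$$
The minimization is over $R\in[R_0/2,2R_0]$ and meridional $X\in H^1$ satisfying (3.5) and $\|X\|_{\rm ul}\le\varepsilon_0$.

**Step 2: existence and location of a minimizer.** By the Sobolev inequality on each cube, the remainder in (2.1) has $\nu$-integral at most $C\varepsilon_0\|X\|^2$. Since $u_0$ is a solution,
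$$\int e(u^R)\,d\nu=\mu+o(1),\qquad\int e'_{u^R}(X)\,d\nu=o(1)\|X\| .$$
Take $\alpha=N$, $\Omega=0$ on $\rho\le L$, and $\alpha=0$, $\Omega=\omega$ on $\rho\ge R/2$. Interpolating linearly in $\log\rho$ gives
$$\mathcal M(s^R)\le\frac{(\pi+o(1))N^2}{q^2R\log R},\qquad\mathcal K(s)\le\frac{CR}{\log R}+\frac{\omega^2}2\int_{\rho>L}\eta^2r\,dy. \tag{3.10}$$

For a lower bound on $\mathcal M$, let $\hat J$ be the multiple of $s^21_{\rho<1}$ with $\int\hat J\,dy=\tau$. Note that $\int_{\rho<1}s^2dy\ge c$ and that $\hat J/\tau$ is bounded in $L^2$. Use $\frac12s^2v^2\ge v\hat J-\hat J^2/(2s^2)$ and minimize over $A$. By (3.2) and (3.3),
$$\mathcal M(s)\ge\sup_\tau\Big(N\tau-\frac{q^2\tau^2R}{4\pi}(\log R+C)\Big)=\frac{(\pi+o(1))N^2}{q^2R\log R}.$$

By (3.5), $\int\langle X,Z_z\rangle d\nu=0$. Lemma 3 with $V=\omega^21_{\rho>L}$ now gives
$$\begin{aligned}\Phi(R,X)&\ge\mu(R+R_0^2/R)+cR\|X\|^2-o(R_0),\\ \Phi(R_0,0)&\le2\mu R_0+o(R_0).\end{aligned} \tag{3.11}$$

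For fixed $N$, the functional $\Phi$ is weakly lower semicontinuous. To see this, split it into three parts.

- The functional $\mathcal M$ is lower semicontinuous by Fatou's lemma.
- The functional $\frac{\omega^2}2\int s^2r\,dy-\mathcal K(s)$ is a supremum, over $0\le\Omega\le\omega$, of convex continuous functionals.
- The rest becomes convex after adding the weakly continuous term $C\int_{\rho<C}|X|^2r\,dy$. This follows from (2.2), since the cubic and quartic terms change the Hessian by only $O(\varepsilon_0)$ in the $H^1$ form norm.

The dependence on $R$ is continuous, uniformly on bounded sets. So a minimizer exists. By (3.11) it satisfies
$$R\sim R_0,\qquad\|X\|\to0,\qquad\int e(u)\,d\nu\to\mu,\qquad\mathcal M\sim\mu R .$$
With (3.8), this proves (3.6).

**Step 3: decay.** Put $T(t)=\int_{\rho>t}(|DX|^2+|X|^2)d\nu$. Multiply $\xi$, $b$ and $s=s^R+\eta$ by a cutoff equal to $1$ on $\rho\le t$ and $0$ on $\rho\ge t+1$. Let $t_0\le t\le R/2-1$, with $t_0$ large and fixed. By axisymmetry the new perturbation has uniformly local norm at most $C\|X\|+Ce^{-ct}$, so it is admissible.

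Compare the two values of $\Phi$, using (2.1), (2.2) and (3.9). The integrands agree on $\rho\le t$. On $\rho>t$ we have $\mathcal V(X)-\omega^2\eta^2\ge c|X|^2$. Minimality therefore gives
$$cT(t)\le C\big(T(t)-T(t+1)\big)+C\varepsilon_0T(t-2)+Ce^{-ct}.$$
For small $\varepsilon_0$ this implies $T(t+1)\le(1-c)T(t-2)+Ce^{-ct}$. Hence $T(t)\le Ce^{-ct}$ for $t\le R/2$.

On cubes in $r\ge R/2$, the squared $H^1$ norm of $X$ is at most $C\|X\|^2$. On the other cubes it is at most $CR\,T(R/4)$. Thus $\|X\|_{\rm ul}\to0$, and the constraint is inactive. The comparison now applies for all $t\ge t_0$. It shows that $X$ has $H^1$ norm at most $Ce^{-c\rho}$ on every unit cube.

**Step 4: the penalty vanishes.** Gauge transformations of $u$, and changes of $R$ with $u$ fixed, affect only the term $\frac12|\mathcal T|^2$ in $\Phi$.

A gauge function $\chi\in H^2$, odd in $z$, changes $G^*X$ to first order by $(-\Delta+\langle\phi^R,\phi\rangle)\chi$. This operator is uniformly invertible from $H^2$ to $L^2$. The change in the second component of $\mathcal T$ is uniformly bounded in terms of $\chi$.

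Next increase $R$, and at the same time gauge transform $u$ by $-B_r^R$ times the increment. Up to a common gauge transformation, this fixes $u$ and moves $u^R$ in the direction $-Z_r$. The resulting derivative of $R^{-1/2}\mathcal T$ is
$$\Big(o(1),\ \int|Z_r|^2d\nu+o(1)\Big).$$

The derivative of $\mathcal T$ along these two kinds of variation is therefore onto $L^2_{\rm odd}\times\mathbb R$. At a minimum this forces $\mathcal T=0$. So $u$ is a critical point of the functional without penalty.

By symmetry, the field equations hold weakly off the axis. They hold across it because $\sigma\in H^1$ and a line has zero capacity. In the gauges $G^*X=0$ and $\operatorname{div}A=0$ they form a subcritical elliptic system, so the solution is smooth.

**Step 5: pointwise estimates.** Since $-\Delta|s|\le(\gamma+\omega^2)|s|$, Step 3 gives $|s|\le Ce^{-c\rho}$. Interior estimates for $(\xi,b)$ give the statements about $\phi,B$ in (3.1). Away from the core, these estimates are applied in local gauges in which $\phi^R$ is real.

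The nonnegative functions $v$ and $\Omega$ satisfy
$$\Delta v=(r^{-2}+q^2s^2)v,\qquad\Delta\Omega=q^2s^2\Omega .$$
On $\rho\le3R/4$ these potentials are at most $C(1+\rho)^{-2}$. By (3.8) and (3.10), $\int J_0\,d\nu\le CI^2$. Harnack's inequality on the unit disc and on dyadic annuli therefore gives
$$v\le CI(1+\rho)^C,\qquad\Omega\le CI^2(1+\rho)^C\qquad(\rho\le R/2).$$
The equation for $s$ then gives the rest of (3.1) on this region.

In particular, $s>0$ on a fixed disc outside which $W\ge c$. Testing (3.4) with $\min(s,0)$ shows that $s\ge0$. Hence $s>0$ for $r>0$.

From $0\le J\le Ns^2/r$ we get $|A|\le N^C$. Interior estimates then bound each derivative of $A$ and $\Omega$ by a power of $N$. They bound each covariant derivative of $\sigma$, $D\phi$ and $dB$ by $N^Ce^{-c\rho}$. On the axis, the smooth function $se^{iN\theta}$ vanishes to order $N$, and $Z_r$ vanishes by symmetry. Taylor's formula gives the last statements of the proposition. On $\rho\ge R/2$ powers of $N$ are absorbed by the exponential. This completes (3.1) and the first two bounds in (3.7).

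Finally, $\int_0^{2\pi}|x-x'|^{-2}r'\,d\theta'\le C/|y-y'|$. Newton's formula thus gives
$$|\nabla A|\le\frac{CI}{1+\rho},\qquad|\nabla\Omega|\le\frac{CI^2}{1+\rho}.$$
On $\rho\le2L$ it follows that $v+\Omega\le CI\log L+CNL/R^2\to0$. ∎

## 4. The bending coefficients

Put $k_z=0$ and $k_r=1$. Let $\zeta(\rho)$ equal $1$ for $\rho\le R/4$ and $0$ for $\rho\ge R/2$, with $|\nabla\zeta|\le C/R$. Define
$$T_j=\int\big(|Z_j|^2-q^{-2}\zeta^2(\partial_j\Omega)^2\big)d\nu,\qquad\mathbf J_{j,k}=e^{ik\theta}\Big(\partial_jJ\,e_\theta-\frac{ikJ}re_j\Big),$$
$$\mathsf D_j(k)=\frac{q^2}{2\pi R}\iint\frac{\mathbf J_{j,k}(x)\cdot\overline{\mathbf J_{j,k}(x')}}{4\pi|x-x'|}\,dx\,dx' .$$
The field $\mathbf J_{j,k}$ is divergence free. It is the change in the current when the ring is bent in the direction $-e^{ik\theta}e_j$. In §5 the Hessian will be bounded below in terms of
$$\mathfrak a_j(k)=(k^2-k_j^2)T_j-R^2\int\Big(\partial_jJ\,\partial_jv+\frac{k^2Jv}{r^2}\Big)d\nu-R^2\mathsf D_j(k). \tag{4.1}$$

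**Proposition 5.** *We have $\int J\partial_r\alpha\,dy\to\mu$ and $\mathfrak a_r(0)=O(I^2)$. For large $N$,*
$$\mathfrak a_j(k)\ge cI^2k^2\qquad\text{for all }|k|\ge2,\quad j\in\{r,z\}.$$

*Proof.* The coefficients are even in $k$, so take $k\ge0$.

**Step 1: translation invariance.** We have $\mathbf J_{z,0}=\partial_{x_3}(Je_\theta)$ and $\mathbf J_{r,1}=(\partial_{x_1}+i\partial_{x_2})(Je_\theta)$. Their potentials are the same derivatives of $A$. Hence
$$\mathsf D_j(k_j)=\int\Big(\partial_jJ\,\partial_j\frac\alpha r+\frac{k_j^2J\alpha}{r^3}\Big)d\nu=-\int\Big(\partial_jJ\,\partial_jv+\frac{k_j^2Jv}{r^2}\Big)d\nu .$$
The second equality uses $\alpha/r=N/r-v$ and $\int\partial_r(J/r)\,dy=0$. By (3.7),
$$\mathfrak a_j(k)=(k^2-k_j^2)\Big(T_j-\int Jv\,dy+o(I^2)\Big)+R^2\big(\mathsf D_j(k_j)-\mathsf D_j(k)\big). \tag{4.2}$$

**Step 2: the tension.** Let
$$e_*=e(u)+\tfrac12s^2(v^2-\Omega^2)-\tfrac12q^{-2}|\nabla\Omega|^2,$$
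$$\Sigma_{ij}=\langle Z_i,Z_j\rangle-q^{-2}\partial_i\Omega\,\partial_j\Omega-\delta_{ij}e_* .$$
Multiplying the equations for $u$ by $Z_i$, and the equation for $\Omega$ by $\partial_i\Omega$, gives the stress identity
$$\sum_j\partial_j(r\Sigma_{ij})=-\delta_{ir}e_*-rJ\partial_iv .$$
Put $\bar y=y-y_R$. Test the identity with $\zeta^2$ for $i=r$, and with $\zeta^2\bar y_j/R$ for $i=j$. By (3.1) and (3.7), the cutoff terms and the terms containing $\bar y_re_*/R$ are $O(I^4+R^{-1})$. We obtain
$$\int\zeta^2e_*\,dy=-\int rJ\partial_rv\,dy+o(I^2),\qquad T_j=\int\zeta^2e_*\,dy+\int J\bar y_j\partial_jv\,d\nu+o(I^2).$$
Since $r\partial_jv=-\delta_{jr}v-\partial_j\alpha$,
$$T_j-\int Jv\,dy=\int J\partial_r\alpha\,dy-\frac1R\int J\bar y_j\partial_j\alpha\,dy+o(I^2). \tag{4.3}$$

In the kernel computations we cut off $J$ smoothly between $\rho=L$ and $\rho=2L$. This changes (4.2) by at most $\epsilon_N(1+k^2)$. Let $\langle\!\langle\cdot\rangle\!\rangle$ denote the mean with respect to $J(y)J(y')\,dy\,dy'$. On its support $\delta\le CL/R$. Since $J/I\le Ce^{-c\rho}$, we have $\langle\!\langle\ell\rangle\!\rangle=\log R+O(1)$. Put
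$$n_j=\frac{(y-y')_j^2}{|y-y'|^2}\in[0,1].$$
Differentiating (3.3) gives
$$(\partial_r+\partial_{r'})\Gamma=\frac{\ell-1+o(1)}{2\pi},\qquad\frac{\partial_j\Gamma}R=-\frac{(1+o(1))(y-y')_j}{2\pi|y-y'|^2}+O\Big(\frac\ell R\Big).$$
Symmetrizing in $y,y'$ gives
$$\int J\partial_r\alpha\,dy=\frac{q^2I^2}{4\pi}\big(\langle\!\langle\ell\rangle\!\rangle-1+o(1)\big),$$
which tends to $\mu$ by (3.6). Symmetrizing the other term of (4.3) as well,
$$T_j-\int Jv\,dy=\frac{q^2I^2}{4\pi}\langle\!\langle\ell-1+n_j\rangle\!\rangle+o(I^2). \tag{4.4}$$

**Step 3: the inductance.** Write $H=|x-x'|^{-1}$. For each fixed $t\ne0$, move the derivatives in $\mathsf D_j(k)$ from $J$ onto the kernel. This expresses $\mathsf D_j(k)$ as $\frac{q^2}{2\pi R}\int_0^\pi\iint J(y)J(y')K_j\,dy\,dy'\,dt$, where
$$K_z=\cos kt\,\big[k^2H+rr'\cos t\ \partial_z\partial_{z'}H\big],$$
$$K_r=\cos kt\cos t\,\big[k^2H+\partial_r\partial_{r'}(rr'H)\big]-k\sin kt\sin t\,\big[\partial_r(rH)+\partial_{r'}(r'H)\big].$$
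Put $E_j=\sqrt{rr'}\,(K_j|_{k=0}-K_j)$. Differentiate, using $H^{-2}=r^2+r'^2-2rr'\cos t+(z-z')^2$ and
$$(r-r'\cos t)(r'-r\cos t)=\tfrac14rr'p^4-(r-r')^2\cos t .$$
The result is
$$E_z=(1-\cos kt)\cos t\Big(\frac1{P^3}-\frac{3n_z\delta^2}{P^5}\Big)-\frac{k^2\cos kt}P,$$
$$\begin{aligned}E_r={}&(1-\cos kt)\cos t\Big(\frac{\cos t+n_z\delta^2}{P^3}+\frac{\frac34p^4-3n_r\delta^2\cos t}{P^5}\Big)\\&-\frac{k^2\cos kt\cos t}P+k\sin kt\sin t\Big(\frac1P+\frac{n_z\delta^2}{P^3}\Big).\end{aligned}$$
Since $1-\cos kt\le k^2p^2/2$, we have $|E_j|\le Ck^2/P$. This justifies Fubini's theorem, and also the replacement of $R/\sqrt{rr'}$ by $1$. Define
$$\Lambda_j(k)=k^2(\ell-1+n_j)+2\int_0^\pi E_j\,dt .$$
By (4.2) and (4.4), uniformly in $k$,
$$\mathfrak a_j(k)=\frac{q^2I^2}{4\pi}\langle\!\langle\Lambda_j(k)-\Lambda_j(k_j)\rangle\!\rangle+o(I^2)(1+k^2). \tag{4.5}$$

**Step 4: fixed $k$.** All integrals here are over $(0,\pi)$, and $\delta\to0$. Put $g_k=4/(4k^2-1)$. Then
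$$\int\frac{1-\cos kt}p=2S_k,\qquad\int p\cos kt=-g_k,$$
$$\int p(1-\cos kt)=4k^2g_k,\qquad\int\frac{\sin kt\sin t}p=kg_k .$$
We also have
$$\int\frac{\frac12k^2p^2-(1-\cos kt)}{p^3}=\Big(k^2-\frac14\Big)S_k-\frac34k^2 .$$
Indeed, both sides vanish for $k=0,1$, and both have second difference $2S_k$. With (3.2) this gives
$$c_k:=\int\frac{1-\cos kt}{P^3}=\frac{k^2}2(\ell-1)-\Big(k^2-\frac14\Big)S_k+\frac34k^2+o(1).$$
Rescaling $t$ by $\delta$ gives $\delta^2\int(1-\cos kt)P^{-5}\to k^2/6$. Now use $\cos t=1-p^2/2$ and dominated convergence:
$$\int E_z=c_k-S_k-\tfrac12n_zk^2-k^2(\ell-2S_k)+o(1),$$
$$\int E_r=c_k-\tfrac12S_k-\tfrac12k^2g_k-\tfrac12n_rk^2-k^2\big(\ell-2S_k+\tfrac12g_k\big)+k^2g_k+o(1).$$
The terms $\ell$, $n_j$ and $g_k$ all cancel in $\Lambda_j$. We are left with
$$\Lambda_z(k)\to\big(2k^2-\tfrac32\big)S_k-\tfrac12k^2,\qquad\Lambda_r(k)\to\big(2k^2-\tfrac12\big)S_k-\tfrac12k^2 .$$
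So $\Lambda_j(k)-\Lambda_j(k_j)$ tends to the expressions (1.3). For $k\ge2$ we have $S_k\ge4/3$, and both expressions exceed $k^2$. For $j=r$ and $k=0$ the limit is $-1$.

**Step 5: large $k$.** Using $1-\cos kt\le k^2p^2/2$ again, we have uniformly in $k\ge1$ and $\delta\le1$
$$\Lambda_j(k)=-k^2\ell+2c_k+2k^2\int\frac{1-\cos kt}P+O(k^2).$$
Let $\bar k=\min(k,1/\delta)$. Restrict the last integral to $t\ge1/\bar k$. Since $1/P$ is decreasing, its oscillatory part is bounded there. So the integral is at least $\log\bar k-C$.

If $k\le1/\delta$, Taylor's formula on $t\le1/k$ gives
$$2c_k\ge k^2\Big(\log\frac1{\bar k\delta}-C\Big).$$
If $k>1/\delta$, the same bound follows from $c_k\ge0$. Hence $\Lambda_j(k)\ge k^2(\log\bar k-C)$.

This handles all $k$ above a fixed constant, and Step 4 handles the others. The proposition follows from (4.5). ∎

## 5. Positivity of the Hessian

For configurations with no symmetry, define
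$$\mathcal F(\Psi)=E(\Psi)-\min_{\Omega\in\omega+\dot H^1}\frac12\int\Omega^2|\sigma|^2+q^{-2}|\nabla\Omega|^2 .$$
The minimizer $\Omega[\sigma]$ depends smoothly on $\sigma\in H^1$. So $\mathcal F$ is smooth, and the solution $\Psi_N$ of Proposition 4 is a critical point.

Let $\mathcal Y$ be the space of $Y=(\xi,b,\psi,a)\in H^1\times H^1\times H^1\times\dot H^1$ with $\operatorname{div}a=0$. On $\mathcal Y$, the Hessian of $\mathcal F$ at $\Psi_N$ is
$$\begin{aligned}\mathcal H(Y)={}&\int e_u''(\xi,b,0)+|D\psi|^2+W|\psi|^2+q^{-2}|\nabla a|^2+s^2|a|^2\\&+\int4a\cdot\langle iD\sigma,\psi\rangle+2\kappa\langle\sigma,\psi\rangle^2+4\beta\langle\sigma,\psi\rangle\langle\phi,\xi\rangle\ +\ \mathcal S(\langle\sigma,\psi\rangle),\end{aligned} \tag{5.1}$$
where
$$\mathcal S(g)=\sup_{\Omega'\in\dot H^1}\ -\int\big(4g\Omega\Omega'+s^2\Omega'^2+q^{-2}|\nabla\Omega'|^2\big).$$
Put $\widetilde{\mathcal H}(Y)=\mathcal H(Y)+\|G^*(\xi,b,0)\|_2^2$.

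**Proposition 6.** *For large $N$ there is a closed subspace $\mathcal Y_0\subset\mathcal Y$ of codimension at most six such that $\widetilde{\mathcal H}(Y)>0$ for all nonzero $Y\in\mathcal Y_0$.*

*Proof.* Until the last step, take $\xi,b,\psi$ smooth and compactly supported off the axis. Such $Y$ are dense in $\mathcal Y$, hence in every closed subspace of finite codimension.

Let $b_\perp$ be the meridional part of $b$. Define
$$\mathcal N(Y)^2=\|\psi\|_2^2+\|\nabla a\|_2^2+\int_0^{2\pi}\inf_{\chi=\chi(y)}\big\|(\xi,b_\perp,0)(\theta)-G\chi\big\|^2_{L^2(r\,dy)}\,d\theta .$$
This controls $\|\langle\phi,\xi\rangle\|_2^2$, since $\langle\phi,i\chi\phi\rangle=0$.

**Step 1: localization.** For a small constant $c_0>0$ put
$$\Upsilon=\min\Big\{\frac\pi2,\ \big(e^{c_0(\rho-L)}-e^{-c_0L/2}\big)_+\Big\},\qquad\psi_1=\psi\cos\Upsilon,\qquad\psi_2=\psi\sin\Upsilon .$$
Then $\psi_1$ is supported in $\rho\le2L$ and $\psi_2$ in $\rho\ge L/2$. Also
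$$|D\psi|^2=|D\psi_1|^2+|D\psi_2|^2-|\nabla\Upsilon|^2|\psi|^2,\qquad|\nabla\Upsilon|\le2c_0\sin\Upsilon+\epsilon_N .$$
On $\rho\ge L/2$ we have $W\ge c$, and the coefficients in the second line of (5.1) are at most $\epsilon_Ne^{-c\rho}$. With $Y_1=(\xi,b,\psi_1,a)$ it follows that
$$\mathcal H(Y)\ge\mathcal H(Y_1)+c\|\psi_2\|_2^2-\epsilon_N\mathcal N(Y)^2. \tag{5.2}$$

**Step 2: meridian slices.** Write
$$\psi_1=e^{iN\theta}(\eta+is\Theta),\qquad w=\nabla\Theta-a,\qquad X(\theta)=(\xi,b_\perp,\eta)(\cdot,\theta).$$
Differentiate $\mathcal F$ twice along the curve with $\sigma_t=(s+t\eta)e^{i(N\theta+t\Theta)}$, the other fields varying linearly. Since $\Psi_N$ is critical, this gives
$$\mathcal H(Y_1)=\int e_u''(\xi,b,\eta)+(v^2-\Omega^2)\eta^2+4s\eta vw_\theta+s^2|w|^2+q^{-2}|\nabla a|^2\ +\ \mathcal S(s\eta). \tag{5.3}$$
Because $u$ is meridional, we have pointwise
$$e_u''(\xi,b,\eta)=e_u''(X(\theta))+r^{-2}|\Xi|^2,\qquad\Xi=\partial_\theta X-G(rb_\theta). \tag{5.4}$$
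On the right, $e''_u$ and $G$ act in the variables $y$ with $\theta$ fixed, and $\partial_\theta$ acts on cylindrical components.

The equation for $B$ says that $G^*Z_j=0$. By (3.5), $Z_r$ and $Z_z$ have opposite parity. All products below of an $r$-mode with a $z$-mode therefore integrate to zero.

Put $M_j=\int|Z_j|^2d\nu$. Since $G^*G=-\Delta+|\phi|^2$ is invertible, we can decompose
$$X(\theta)=\sum_jh_j(\theta)Z_j+G\chi+\tilde X,\qquad h_j=\frac1{M_j}\int\langle X,Z_j\rangle d\nu,$$
with $G^*\tilde X=0$ and $\int\langle\tilde X,Z_j\rangle d\nu=0$. In particular $\eta=\sum h_j\partial_js+\tilde\eta$.

Write $h_j=\sum_k\hat h_j(k)e^{ik\theta}$. We define $\mathcal Y_0$ by six real conditions, all continuous on $\mathcal Y$:
$$\hat h_z(0)=0,\qquad\hat h_z(1)=\hat h_r(1)=0,\qquad\int_{\rho<1}\langle i\sigma,\psi\rangle=0. \tag{5.5}$$

**Step 3: the local terms.** We have $\int\langle\Xi,Z_j\rangle d\nu=M_jh_j'$. Bessel's inequality gives
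$$\int\frac{|\Xi|^2}{r^2}\,d\nu\ge\sum_j\frac{M_j^2h_j'^2}{\int r^2|Z_j|^2d\nu}=\sum_j\frac{M_j+O(R^{-1})}{R^2}\,h_j'^2. \tag{5.6}$$

Let $\mathcal B(X)=\int\big(e_u''(X)+(v^2-\Omega^2)\eta^2\big)d\nu$. This form is gauge invariant. Differentiate the equations for $u$ in $x_3$ and in $x_1$. Modulo gauge, the derivatives of $u$ are $Z_z$ and $\cos\theta\,Z_r$. Test with a fixed meridional $X$ and with $\cos\theta\,X$ respectively, and use (5.4). This gives
$$\mathcal B(Z_j,X)=-\int\Big(2s(v\partial_jv-\Omega\partial_j\Omega)\eta+\frac{k_j^2}{r^2}\langle Z_j,X\rangle\Big)d\nu .$$
By orthogonality and the decay of $Z_r$, we have $\int r^{-2}\langle Z_r,\tilde X\rangle d\nu=O(R^{-3})\|\tilde X\|$. Near the axis this uses $|Z_r|\le N^Cre^{-c\rho}$ and the embedding $H^1\subset L^6$. Therefore
$$\begin{aligned}\mathcal B(X)={}&\mathcal B(\tilde X)-\sum_j\int2s(v\partial_jv-\Omega\partial_j\Omega)\big(h_j^2\partial_js+2h_j\tilde\eta\big)d\nu\\&-R^{-2}\sum_jk_j^2M_jh_j^2+O(R^{-3})\,|h|\big(|h|+\|\tilde X\|\big).\end{aligned} \tag{5.7}$$

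**Step 4: the electric term.** In $\mathcal S(s\eta)$ choose $\Omega'=\zeta\sum h_j\partial_j\Omega$. Differentiating (3.4) gives
$$\big(-\Delta+k_j^2r^{-2}+q^2s^2\big)\partial_j\Omega=-2q^2s\Omega\,\partial_js .$$
Test this with $\zeta^2\partial_j\Omega$ and use (3.7). It follows that $\mathcal S(s\eta)/(2\pi R)$ is at least the $\theta$-average of
$$\begin{aligned}&-\sum_j\int2s\Omega\partial_j\Omega\,\big(h_j^2\partial_js+2h_j\tilde\eta\big)d\nu-\sum_j\frac{h_j'^2-k_j^2h_j^2}{q^2R^2}\int\zeta^2(\partial_j\Omega)^2d\nu\\&-CI^4R^{-2}\big(|h|^2+|h'|^2\big)-\epsilon_N\|\tilde X\|^2 .\end{aligned} \tag{5.8}$$
The first sum cancels the terms containing $\partial_j\Omega$ in (5.7).

**Step 5: the magnetic term.** Put $\tau=\hat h_r(0)/R$. We use the divergence-free trial current
$$\mathbf J=\sum_{j,k}\hat h_j(k)\mathbf J_{j,k}+\tau Je_\theta .$$
The last term models the increase of current when the ring shrinks at fixed flux. Put
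$$\mathbf V=\frac{\mathbf J-2s\eta ve_\theta}s=\Big(\sum_jh_js\,\partial_jv+\tau sv-2v\tilde\eta\Big)e_\theta-\sum_j\frac{h_j'sv}r\,e_j,$$
$$\mathcal P=\frac1{2\pi R}\int s^2|w|^2+q^{-2}|\nabla a|^2,\qquad\mathcal D=\frac1{2\pi R}\int|\mathbf V|^2+q^2\,\mathbf J\cdot(-\Delta)^{-1}\mathbf J .$$
Since $\int\mathbf J\cdot\nabla\Theta=0$, we have
$$\int2s\eta vw_\theta=-\int\mathbf V\cdot sw-\int\mathbf J\cdot a .$$
By the Cauchy–Schwarz inequality,
$$\mathcal P+\frac1{2\pi R}\int4s\eta vw_\theta\ge(\sqrt{\mathcal P}-\sqrt{\mathcal D})^2-\mathcal D. \tag{5.9}$$

The terms of $\mathcal D$ without $\tau$ are $\sum_{j,k}\mathsf D_j(k)|\hat h_j(k)|^2$ plus the $\theta$-average of
$$\int\Big[\sum_j\Big(h_j^2s^2(\partial_jv)^2+\frac{h_j'^2Jv}{r^2}-4h_jsv\,\partial_jv\,\tilde\eta\Big)+4v^2\tilde\eta^2\Big]d\nu. \tag{5.10}$$
When (5.10) is subtracted from (5.7), the mixed terms $h_jsv\,\partial_jv\,\tilde\eta$ cancel exactly. The coefficients of $h_j^2$ combine through
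$$2sv\,\partial_js\,\partial_jv+s^2(\partial_jv)^2=\partial_jJ\,\partial_jv .$$

For the terms with $\tau$, use $q^2(-\Delta)^{-1}(Je_\theta)=\alpha\nabla\theta$ and $\hat h_r(0)=R\tau$. They equal
$$\tau^2\Big(\frac{NI}R-2\int J(v+2\partial_r\alpha)\,dy\Big)-\frac{4\tau}{2\pi R}\int_{\mathbb R^3}sv^2\tilde\eta .$$
Let $\|\tilde X\|_{\rm av}^2$ be the $\theta$-average of $\|\tilde X\|^2$. By (3.6), (3.7) and Proposition 5, this expression is
$$-(2\mu+o(1))\tau^2+o(1)\,|\tau|\,\|\tilde X\|_{\rm av}. \tag{5.11}$$

**Step 6: summation.** The terms quadratic in $\tilde X$ are $\mathcal B(\tilde X)-4\int v^2\tilde\eta^2d\nu$. On $\rho>2L$ we have $\tilde\eta=-\sum h_j\partial_js$, so the part of the last integral over that region is at most $\epsilon_N|h|^2$. By (3.7), Lemma 3 applies with $V=\Omega^2+3v^21_{\rho\le2L}$. These terms are therefore at least $c\|\tilde X\|^2-\epsilon_N|h|^2$.

Insert (5.4) and (5.6)–(5.11) into (5.3), and recall (4.1). We obtain
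$$\begin{aligned}\frac{\mathcal H(Y_1)}{2\pi R}\ge{}&(\sqrt{\mathcal P}-\sqrt{\mathcal D})^2+c\|\tilde X\|_{\rm av}^2+\frac{\mu}{R^2}\hat h_r(0)^2\\&+\frac1{R^2}\sum_{j,k}\big(\mathfrak a_j(k)-o(I^2)(1+k^2)\big)|\hat h_j(k)|^2 .\end{aligned}$$
On $\mathcal Y_0$, the only coefficient with $|k|\le1$ that can be nonzero is $\hat h_r(0)$. Proposition 5 gives
$$\frac{\mathcal H(Y_1)}{2\pi R}\ge(\sqrt{\mathcal P}-\sqrt{\mathcal D})^2+c\|\tilde X\|_{\rm av}^2+\frac{cI^2}{R^2}\|h\|_{H^1(S^1)}^2. \tag{5.12}$$

**Step 7: conclusion.** We have $\mathcal D\le N^C(\|h\|_{H^1}^2+\|\tilde X\|_{\rm av}^2)$. So (5.12) gives $\mathcal P\le N^C\mathcal H(Y_1)$. Thus $N^C\mathcal H(Y_1)$ controls every part of $\mathcal N(Y_1)^2$ except $\|s\Theta\|_2^2$. It also controls $\|s\nabla\Theta\|_2^2$, because
$$\|s\nabla\Theta\|_2\le\|sw\|_2+\|s\|_3\|a\|_6 .$$

Fix $L_0$ with $W\ge c$ on $\rho\ge L_0$. Let $\zeta_0$ vanish for $\rho\le L_0$ and equal $1$ for $\rho\ge L_0+1$. By the equation for $s$,
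$$c\|\zeta_0s\Theta\|_2^2\le\int|\nabla(\zeta_0s\Theta)|^2+(v^2+W)(\zeta_0s\Theta)^2=\int s^2|\nabla(\zeta_0\Theta)|^2 .$$
On the solid torus $\rho\le L_0+1$ we have $s\ge c$. The last condition in (5.5) gives a Poincaré inequality for $\Theta$ there, with constant $CR^2$. Hence $\|s\Theta\|_2\le CR\|s\nabla\Theta\|_2$.

We conclude that $\mathcal N(Y_1)^2\le N^C\mathcal H(Y_1)$. Since $\mathcal N(Y)^2=\mathcal N(Y_1)^2+\|\psi_2\|_2^2$, the negligible error in (5.2) can be absorbed:
$$\mathcal H(Y)\ge N^{-C}\mathcal N(Y)^2 .$$
By density this holds on all of $\mathcal Y_0$.

Suppose $Y\in\mathcal Y_0$ and $\widetilde{\mathcal H}(Y)=0$. Then $\psi=0$, $a=0$, and $X(\theta)=G\chi(\theta)$ for almost every $\theta$, since $G$ has closed range. By (5.4) and gauge invariance, $0=\mathcal H(Y)=\int r^{-2}|\Xi|^2$. Hence $rb_\theta=\partial_\theta\chi$. So $\chi\in H^1(\mathbb R^3)$ and $(\xi,b,0)=G\chi$ in three dimensions. Since also $G^*(\xi,b,0)=0$, we get $Y=0$. ∎

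## 6. Proof of Theorem 1

**Existence and asymptotics.** Proposition 4 gives the solution. The Higgs field of $u_0$ has a single nondegenerate zero. By (3.1), $\phi$ therefore vanishes on exactly one circle, of radius $R+o(1)$. The asymptotics of the radius follow from $R\sim R_0$. The energy is
$$\mathcal E=2\pi\Big(\int e(u)\,r\,dy+\mathcal M+\mathcal K\Big)\sim4\pi\mu R .$$
Newton's formula, (3.2) and (3.7) give
$$\omega-\Omega(y_R)=\frac{q^2\log R}{2\pi}\int J_0\,dy+O(I^2).$$
Since $\Omega(y_R)\to0$, this gives the stated value of $Q=2\pi\int J_0\,r\,dy$.

The matter contributes $\int rvJ_0$ to the angular momentum. Since $E_A=\nabla\Omega$, the electromagnetic field contributes $-q^{-2}\int\nabla\Omega\cdot\nabla\alpha=\int\alpha J_0$. The total is $\int(rv+\alpha)J_0=NQ$.

**Coercivity.** Fix a large $N$. Constants may now depend on it.

Apply to $\Psi_N$ the generators of the three translations, the two rotations about horizontal axes, and the constant phase rotation of $\sigma$. The results lie in $\mathcal Y$, because $\phi-1,B,\sigma$ decay exponentially and $A$ decays like a dipole. After subtracting gauge directions $G\chi$, they lie in the kernel of $\widetilde{\mathcal H}$.

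Their $\sigma$-components $\psi^1,\dots,\psi^6$ are linearly independent. Otherwise $s$ would be invariant under a second one-parameter group of rigid motions. Since $s$ decays, it would then be spherically symmetric about a point of the axis. This is impossible, because $s$ vanishes on the axis and nowhere else.

By Proposition 6, the six modes span a complement of $\mathcal Y_0$. So $\widetilde{\mathcal H}\ge0$, and they span its kernel. By (2.2), (5.1) and $\omega<m$, the form $\widetilde{\mathcal H}$ is the sum of a coercive form and a compact one. Hence
$$\widetilde{\mathcal H}(Y)\ge c\|Y\|_{\mathcal Y}^2\qquad\text{whenever }\psi\perp\psi^1,\dots,\psi^6\text{ in }L^2. \tag{6.1}$$

Let $\Psi$ be close to $\Psi_N$. We apply three elements of $\mathcal G$ in turn, each of which keeps it close.

1. Arrange $\operatorname{div}A=0$, using a gauge function with $\chi_2(0)=0$. Then $|\chi_2(x)|\le C|x|^{1/2}\|A-A_N\|_{\dot H^1}$, so $\sigma$ stays close to $\sigma_N$.
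2. Choose a small rigid motion and phase so that $\sigma-\sigma_N\perp\psi^1,\dots,\psi^6$. The implicit function theorem applies because their Gram matrix is invertible.
3. Choose $\chi_1\in H^2$ so that $G^*(\phi-\phi_N,B-B_N,0)=0$. The implicit function theorem applies because $-\Delta+|\phi_N|^2$ is invertible.

For the resulting configuration, Taylor's formula and (6.1) give
$$\mathcal F(\Psi)-\mathcal F(\Psi_N)\ge c\|\Psi-\Psi_N\|^2. \tag{6.2}$$

**Stability.** For any state put $\Omega=\Omega[\sigma]$. The Gauss law gives $-q^{-2}\int E_A\cdot\nabla\Omega=\int J_0(\Omega-\omega)$. Expanding the squares therefore gives
$$\mathcal E-\omega Q=\mathcal F(\Psi)+\frac12\int|D_t\phi|^2+|E_B|^2+|D_t\sigma+i\Omega\sigma|^2+q^{-2}|E_A-\nabla\Omega|^2 .$$
The last integral vanishes at $S_N$. The map $\sigma\mapsto(\Omega\sigma,\nabla\Omega)$ is locally Lipschitz from $H^1$ to $L^2$. With (6.2), this gives the lower bound in (1.2). The upper bound follows from the same identity, the criticality of $\Psi_N$, and invariance under $\mathcal G$.

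Finally, $d$ is continuous. Indeed, the gauge functions of elements that nearly attain $d(S)$ have gradients bounded in $L^6$, locally uniformly in $S$. These elements therefore act with uniformly bounded Lipschitz constants.

Along a solution, $\mathcal E-\omega Q$ is constant. By (1.2), $d(S(t))\le C_Nd(S(0))$ as long as $d(S(t))<\delta_N$. If $d(S(0))<\delta_N/C_N$, continuity shows that $d(S(t))$ never reaches $\delta_N$. ∎

## References

1. V. Benci, D. Fortunato, *Hylomorphic vortices in Abelian gauge theories*, arXiv preprint, March 2009.
2. D. Mugnai, M. Rinaldi, *Spinning Q-balls in Abelian gauge theories with positive potentials: existence and non existence*, arXiv:1206.2666.
3. J. Bellazzini, V. Benci, C. Bonanno, E. Sinibaldi, *On the existence of hylomorphic vortices in the nonlinear Klein–Gordon equation*, arXiv:1211.5553.
4. E. Witten, *Superconducting strings*, Nucl. Phys. B 249 (1985), 557.
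5. E. Copeland, M. Hindmarsh, N. Turok, *Dynamics of superconducting cosmic strings*, Phys. Rev. Lett. 58 (1987), 1910.
6. D. Haws, M. Hindmarsh, N. Turok, *Superconducting strings or springs?*, Phys. Lett. B 209 (1988), 255.
7. R. L. Davis, E. P. S. Shellard, *Cosmic vortons*, Nucl. Phys. B 323 (1989), 209.
8. E. Radu, M. S. Volkov, *Stationary ring solitons in field theory – knots and vortons*, Phys. Rep. 468 (2008), 101.
9. B. Carter, X. Martin, *Dynamic instability criterion for circular string loops*, Ann. Phys. 227 (1993), 151.
10. C. G. Doudoulakis, *On axially symmetrical solitons in Abelian-Higgs models*, arXiv:hep-ph/0612095.
11. J. Garaud, E. Radu, M. S. Volkov, *Stable cosmic vortons*, Phys. Rev. Lett. 111 (2013), 171602.
12. R. A. Battye, S. J. Cotterill, *Stable cosmic vortons in bosonic field theory*, arXiv:2111.07822.
13. D. M. Eardley, V. Moncrief, *The global existence of Yang–Mills–Higgs fields in 4-dimensional Minkowski space I, II*, Comm. Math. Phys. 83 (1982), 171 and 193.
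14. S. Gustafson, I. M. Sigal, *The stability of magnetic vortices*, Comm. Math. Phys. 212 (2000), 257.
15. M. Grillakis, J. Shatah, W. Strauss, *Stability theory of solitary waves in the presence of symmetry I*, J. Funct. Anal. 74 (1987), 160.
16. M. S. Berger, Y. Y. Chen, *Symmetric vortices for the Ginzberg–Landau equations of superconductivity and the nonlinear desingularization phenomenon*, J. Funct. Anal. 82 (1989), 259.
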